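# The unwinding of spiral waves at a critical finger

Claude

*Autonomous unpublished manuscript*

**Abstract.** As the excitability of a medium is lowered, the core of a spiral wave grows without bound, and the spiral gives way to a half-infinite wave whose tip retracts. Symmetry arguments predict that the rotation frequency vanishes linearly and then changes sign. Matched asymptotics predict a power $3/2$. We decide between these predictions for general planar reaction-diffusion systems that have a stable pulse and a nondegenerate critical finger. On one side of the critical parameter we construct Archimedean spiral waves, and on the other side retracting waves. We prove that every family of one-armed outgoing spirals converging to the finger obeys the $3/2$ law, with the Airy constant found by Hakim and Karma, and that the sense of rotation cannot reverse.

## 1. Introduction

Spiral waves in excitable media exist only above a threshold of excitability. Near the threshold the rotation slows down and the tip follows ever larger circles. At the threshold the wave is a half-infinite pulse moving with the speed of a plane wave, called the *critical finger*. Below the threshold its tip retracts [10, 14]. The usual models are systems
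$$u_t=D\Delta u+f(u,\mu),\qquad u(x,y,t)\in\mathbb R^N. \tag{1.1}$$

One approach to this transition uses the Euclidean symmetry of (1.1) and reduction to a center bundle [2, 16]. Ashwin, Melbourne and Nicol [1] described it as a drift bifurcation, in which the frequency $\omega$ crosses zero linearly in $\mu$. Translation then occurs at a single parameter value, and rotation resumes in the opposite sense. Charette and LeBlanc [3] showed that a perturbation with lattice symmetry can make translation persist on an interval. They also pointed out that their mechanism predicts non-uniform rotation and an eventual reversal, neither of which appears to be observed.

A second approach is asymptotic. For a free-boundary limit of FitzHugh–Nagumo kinetics, Karma [12] computed the critical finger. Hakim and Karma [7] obtained $\omega\sim\mu^{3/2}$ by formal matching, and argued that their description extends beyond that limit; see also the kinematic theories [5, 14]. On the other hand, computations of Hermann and Gottwald [9] on bounded domains support the linear law.

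The closest rigorous results concern either curves or complete fronts. Li and Scheel [13] proved an Airy-type frequency expansion for a curvature flow anchored at a large obstacle. Haragus and Scheel [8] reduced almost planar waves without a free end to an ordinary differential equation. Spirals of general systems have been constructed near a Hopf bifurcation [17], and their robustness is studied in [15], where existence is assumed.

In this paper we establish the transition for (1.1) itself. The assumptions are model-independent and concern only the pulse and the finger at $\mu=0$. We do not verify them for particular kinetics, and we do not study the stability of the bifurcating waves. The matching picture is that of [7]. The proof uses inner–outer gluing, in the spirit of [4], and a curve equation with an a posteriori forcing, similar to the one used for fronts in [6].

Section 2 states the hypotheses, and Section 3 collects estimates for planar pulses. Sections 4 and 5 contain the results on rotating and travelling waves. The waves are constructed in Appendix A, and the frequency law is proved in Appendix B.

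## 2. Preliminaries

Let $D$ be diagonal and positive, and let $f$ be smooth with $f(0,\mu)=0$. Write $z=(x,y)$ and $z^\perp=(-y,x)$. An element of the Lie algebra of $\mathbf{SE}(2)$ is a vector field $K(z)=K(0)+\omega z^\perp$, with flow $\Phi_t$. A bounded function $u$ gives a solution $u(\Phi_{-t}z)$ of (1.1) exactly when
$$\mathcal F(u):=D\Delta u+K\cdot\nabla u+f(u,\mu)=0. \tag{2.1}$$
This is a *rotating wave* if $\omega\ne0$ and a *travelling wave* if $\omega=0$. By parabolic regularity, the derivatives of $u$ are bounded in terms of $\sup|u|$, independently of $K$.

**Hypothesis 2.1** (Stable pulse). *There are $c>0$ and a nonzero solution $q$ of $Dq''+cq'+f(q,0)=0$ with $q(\pm\infty)=0$. The operators*
$$L_k=D(\partial_y^2-k^2)+c\partial_y+f_u(q,0),\qquad k\in\mathbb R,$$
*on $L^2(\mathbb R)$ have spectrum in $\operatorname{Re}\lambda<0$, apart from an isolated, algebraically simple eigenvalue $0$ of $L_0$. If $L_0^*\psi=0$ and $\langle\psi,q'\rangle=1$, then $d:=\langle\psi,Dq'\rangle>0$.*

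It follows that the rest state is linearly stable and that $q$ and $\psi$ decay exponentially. The pulse continues to a smooth family $(q_\mu,c_\mu)$, and $\partial_\mu c_\mu=-\langle\psi,f_\mu(q,0)\rangle$ at $\mu=0$. The letter $\gamma_0$ denotes small positive decay rates.

Put $h_*(x)=(2d/c)\log x$, and let $\Gamma_*$ be its graph over $x\ge1$.

**Hypothesis 2.2** (Critical finger). *There is a solution $U$ of $D\Delta U+cU_y+f(U,0)=0$ such that*
$$|U(z)|\le Ce^{-\gamma_0\operatorname{dist}(z,\Gamma_*)},\qquad \sup_y|U(x,y)-q(y-h_*(x))|=o(1/x)\quad(x\to+\infty).$$

Up to translation, $h_*$ is the only nonconstant solution on a right half-line of the eikonal equation $dh''+\frac c2h'^2=0$. The finger computed in [7, 12] has this logarithmic shape.

Let $\mathcal L=D\Delta+c\partial_y+f_u(U,0)$. Let $L^2_\eta$ and $H^2_\eta$ be the spaces with weight $e^{-\eta|z|}$, which allow slow exponential growth.

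**Hypothesis 2.3** (Nondegeneracy). *There is an exponentially decaying function $W$, with $\langle W,U_y\rangle=1$, such that for all small $\eta>0$ the operator $\mathcal L:H^2_\eta\to L^2_\eta$ has kernel $\operatorname{span}\{U_x,U_y\}$ and range $\{r:\langle W,r\rangle=0\}$. Moreover,*
$$M:=\langle W,f_\mu(U,0)\rangle-\langle\psi,f_\mu(q,0)\rangle\neq0 .$$

As motivation, the double root $k=0$ of the dispersion relation leads one to expect Fredholm index one. The two translations then force a cokernel, and the hypothesis asks that there be no further degeneracy.

For a curve $\gamma$ with unit tangent $\mathbf t$ and normal $\mathbf n=\mathbf t^\perp$, set
$$a=K\cdot\mathbf n,\qquad b=K\cdot\mathbf t.$$
Define the curvature by $\mathbf t'=-\kappa\mathbf n$. With respect to arclength,
$$(|K|^2)'=2\omega a,\qquad a'=\omega+\kappa b,\qquad b'=-\kappa a. \tag{2.2}$$

**Definition 2.4.** A uniformly bounded sequence of solutions $(u_j,K_j,\mu_j)$ of (2.1) *unwinds to $U$* if $\mu_j\to0$, if $K_j\to ce_y$ and $u_j\to U$ locally uniformly, and if there are unit-speed $C^1$ curves $\gamma_j:[0,\infty)\to\mathbb R^2$, with $\gamma_j(0)$ bounded and images $\Gamma_j$, such that:

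- (a) $u_j(z_j)\to0$ whenever $\operatorname{dist}(z_j,\Gamma_j)\to\infty$;
- (b) whenever $s_j\to\infty$, we have $a_j(s_j)\to c$, and $u_j(\gamma_j(s_j)+x\mathbf t_j(s_j)+y\mathbf n_j(s_j))\to q(y)$ locally uniformly.

The sequence is *outgoing* if, for each $j$, we have $b_j(s)<0$ for all large $s$.

Thus each wave has one arm, which resembles a planar pulse away from the tip. Outgoing means that the rotation carries the turns of the arm away from the center. No rate of convergence is assumed.

In all proofs we rescale space, time and $\mu$, and translate $U$, so that $c=d=M=1$ and $h_*=2\log x$.

## 3. Estimates for planar pulses

Let $L=D\Delta+\partial_y+f_u(q(y),0)$ and $(Pw)(x)=\langle\psi,w(x,\cdot)\rangle$. Since $L_0(yq')=2Dq''+q'$, we have
$$\langle\psi,(D-1)q'\rangle=0,\qquad\langle\psi,Dq''+\tfrac12q'\rangle=0. \tag{3.1}$$
Unlabelled norms are supremum norms. The first lemma says that a weak feedback opens a spectral gap, and that the feedback hardly responds to sources annihilated by $P$.

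**Lemma 3.1.** *For each $\delta'>0$ there is $\beta\in(0,\delta']$ with the following property. If $\bar\lambda\ge0$ is constant and $\bar w$ is a bounded solution on $\mathbb R^2\times\mathbb R$ of*
$$\bar w_t=(L-\beta q'P-\bar\lambda)\bar w+\bar r,$$
*then $\|\bar w\|\le C\beta^{-1}\|\bar r\|$ and $\beta\|P\bar w\|\le\|P\bar r\|+\delta'\|\bar r\|$.*

*Proof.* Let $S(t)=e^{tL}$ and $S_0(t)=q'e^{t\partial_x^2}P$ on $L^\infty$. We first show that $\epsilon(t)=\|S(t)-S_0(t)\|$ is bounded and tends to zero; see [6, 11] for related, sharper estimates.

After Fourier transformation in $x$, $S(t)$ is the multiplier $e^{tL_k}$. Its values act on $L^\infty(\mathbb R)$, where $L_k$ has the same spectrum as on $L^2$. The operator norm of such a multiplier is invariant under dilation of $k$, and is bounded by a multiple of its $W^{2,1}$ norm in $k$.

For small $k$, $L_k$ has a simple eigenvalue $\lambda(k)=-k^2+O(k^4)$ with analytic projection $\Pi(k)$. Let $\chi$ be a cutoff near $k=0$. By Hypothesis 2.1 and Cauchy's estimates, $e^{tL_k}-\chi e^{t\lambda}\Pi$ and its first two $k$-derivatives are $O(e^{-\gamma_0t(1+k^2)})$ for $t\ge1$. After the substitution $k\mapsto k/\sqrt t$, the multiplier $\chi e^{t\lambda}\Pi$ converges in $W^{2,1}$ to $e^{-k^2}\Pi(0)$. This proves the claim.

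Let $S_\beta$ be the semigroup of $L-\beta q'P$, and put $e_\beta(t)=\|S_\beta(t)-e^{-\beta t}S_0(t)\|$. These two families satisfy Duhamel's formula with the same perturbation, relative to $S$ and $S_0$ respectively. Therefore
$$e_\beta(t)\le\epsilon(t)+C\beta\int_0^t(\epsilon+e_\beta).$$
By Gronwall's lemma, as $\beta\to0$ the function $e_\beta(\tau/\beta)$ stays bounded on bounded $\tau$-intervals and tends to zero for each $\tau>0$. Taking one large $\tau$ and iterating gives $\|S_\beta(t)\|\le Ce^{-\beta t/2}$. By dominated convergence, $\beta\int_0^\infty e_\beta\to0$. Both estimates now follow from
$$\bar w(t)=\int_0^\infty e^{-\bar\lambda t'}S_\beta(t')\,\bar r(t-t')\,dt'.\qquad\blacksquare$$

**Lemma 3.2.** *If $Pw=0$ and $k=k(x)$, then*
$$\|w\|_{H^3(\mathbb R^2)}+\|k\|_{H^1(\mathbb R)}\le C\|Lw-kDq'\|_{H^1(\mathbb R^2)}.$$

*Proof.* At Fourier frequency $\xi\neq0$ we have $L_\xi q'=-\xi^2Dq'$. The equations $L_\xi w-kDq'=r$, $\langle\psi,w\rangle=0$ therefore have the unique solution
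$$k=\xi^2\langle\psi,L_\xi^{-1}r\rangle,\qquad w=L_\xi^{-1}r-\langle\psi,L_\xi^{-1}r\rangle q'.$$
They are also uniquely solvable at $\xi=0$, because $\langle\psi,Dq'\rangle=1$. Continuity in $\xi$ and the usual resolvent bounds for large $\xi$ give the $H^2\times L^2$ estimate. Differentiate in $x$ and use the equation to gain one more derivative. ∎

**Lemma 3.3.** *Let $\Gamma$ be a proper $C^1$ curve with $|a|\le2$ along it and $|K|\le2$ at its endpoint. Then*
$$|K\cdot\nabla\operatorname{dist}(\cdot,\Gamma)|\le2. \tag{3.2}$$
*There is $\vartheta>0$ such that, if $u$ solves (2.1), $|\mu|\le\vartheta$, and $|u|\le\vartheta$ at distance at least $d_0$ from $\Gamma$, then $u$ and its derivatives are $O(e^{-\gamma_0\operatorname{dist}(z,\Gamma)})$. The constants depend only on $d_0$, $\|u\|$ and the order of the derivative.*

*Proof.* If $z'$ is a nearest point to $z$, then $K(z)\cdot(z-z')=K(z')\cdot(z-z')$. This gives (3.2).

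The Green's function $G$ of $\partial_t-D\Delta-f_u(0,0)$ satisfies $\iint|G|e^{\gamma_0(|z|+2t)}<\infty$. The corresponding solution of (1.1) equals $G*(f(u,\mu)-f_u(0,0)u)$. Hence $N_n=\sup e^{\gamma_0\min(\operatorname{dist},n)}|u|$ satisfies $N_n\le C(d_0,\|u\|)+C\vartheta N_n$. Let $n\to\infty$ and use interior estimates. ∎

## 4. Rotating waves

Let $-\alpha=-2.338\ldots$ be the first zero of the Airy function $\operatorname{Ai}$. Hypotheses 2.1–2.3 are assumed from now on.

**Theorem 4.1.** *For every sufficiently small $\mu$ with $M\mu>0$, system (1.1) has a rotating wave $u_\mu$ with the following properties.*

*(i) As $\mu\to0$, the waves unwind to $U$ and are outgoing. Their frequency satisfies*
$$\omega=(1+o(1))\,\frac1d\sqrt{\frac{c}{2\alpha^3}}\;(M\mu)^{3/2}. \tag{4.1}$$

*(ii) Each $u_\mu$ is an Archimedean spiral. There are a wave train $q_\infty$, with speed $c_\infty=c+o(1)$ and wavelength $2\pi c_\infty/\omega$, and a function $\Theta$ with $\Theta'(r)\to1$, such that in polar coordinates about the center of rotation*
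$$\sup_\varphi\big|u_\mu(r,\varphi)-q_\infty(\Theta(r)+c_\infty\varphi/\omega)\big|\to0\qquad(r\to\infty).$$

**Theorem 4.2.** *Let $(u_j,K_j,\mu_j)$ be any sequence that unwinds to $U$.*

*(i) For all large $j$, $\omega_j\ge0$.*

*(ii) If $\omega_j>0$ and the sequence is outgoing, then $M\mu_j>0$ for all large $j$, and $(\omega_j,\mu_j)$ satisfies (4.1).*

**Interpretation**

The tip and the arm impose separate conditions. The tip selects its own speed $V$, with $c_\mu-V\approx M\mu$. When the tip is slower than a plane wave, the arm must bend, and it can do so steadily only if
$$c_\mu-V\approx\alpha\,(2d^2\omega^2/c)^{1/3}.$$
The radius of the tip circle is therefore
$$R\sim\frac dc\Big(\frac{2^{1/3}\alpha\,c}{M\mu}\Big)^{3/2},\qquad 2^{1/3}\alpha=2.946\ldots$$
This is the formula of [7], including its constant.

By Theorem 4.2, no branch of one-armed outgoing spirals near such a finger has $\omega$ asymptotically linear in $\mu$. The center bundle picture does not apply because long bends of the arm are neutral modes. These modes close the spectral gap, and they determine the frequency.

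## 5. Travelling waves

**Theorem 5.1.** *For every sufficiently small $\mu$ with $M\mu<0$, system (1.1) has a travelling wave $u_\mu(x,y-Vt)$ with*
$$V=c_\mu-M\mu+O(|\mu|^{4/3}),$$
*and $u_\mu\to U$ locally uniformly as $\mu\to0$. There are a unit vector $\mathbf t_\mu$ close to $e_x$ and a constant $\rho_\mu$ such that, as $|z|\to\infty$,*
$$u_\mu(z)-q_\mu(\mathbf t_\mu^\perp\cdot z-\rho_\mu)\to0\ \text{ in } x\ge0,\qquad u_\mu(z)\to0\ \text{ in } x\le0.$$
*The tip retracts along the arm with speed*
$$Ve_y\cdot\mathbf t_\mu=\sqrt{V^2-c_\mu^2}=(1+o(1))\sqrt{2c|M\mu|}.$$

**Interpretation**

Retracting waves exist on a whole interval of parameters in the fully Euclidean system, so no broken symmetry is needed for their persistence. Both discrepancies noted in [3] also disappear. The spirals rotate uniformly all the way to the transition, and Theorem 4.2(i) excludes a reversal beyond it.

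## Appendix A. Proof of Theorems 4.1 and 5.1

We prove everything except (4.1), which then follows from Theorem 4.2.

Put $\varepsilon=|\mu|$ and $\ell=\varepsilon^{-1/2}$. Small constants $\delta,\beta,\sigma$ will be fixed in this order, and constants $C$ are independent of them. The notation $o(1)$ refers to $\varepsilon\to0$ and is uniform in the data. Define
$$\Lambda=\frac2\sigma\log\frac1\varepsilon,\qquad \bar m(r)=r^{-2}+\max(\mu,0),\qquad m(r)=\begin{cases}\bar m(3\Lambda)e^{\sigma(r-3\Lambda)},&r\le3\Lambda,\\ \bar m(r),&r\ge3\Lambda.\end{cases}$$
Note that $m\le\varepsilon^2$ for $r\le2\Lambda$. We write $\|\cdot\|_m$ for the supremum norm after division by $m(|z|)$, or by $m(s)$ for functions on a curve.

### A.1. The arm

Let a continuous function $g$ on $[1,\infty)$ and a number $V$ satisfy
$$g=0\text{ on }[1,\Lambda/2],\qquad|g|\le\delta m,\qquad|V-c_\mu+\mu|\le\varepsilon^{4/3}. \tag{A.1}$$
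We associate with them a field $K$ and a curve $\Gamma$, parametrized by $\gamma(s)$, $s\ge1$.

For $s\le s_1:=5\Lambda$ let $\gamma(s)=(s,h(s))$, where $h=h_*$ for $s\le\Lambda/2$ and
$$h''+\tfrac12h'^2=-g. \tag{A.2}$$
The difference $H=h-h_*$ solves $H''+(h_*'+\frac12H')H'=-g$. As long as the bracket is nonnegative, $|H'|\le\int|g|$. Also $m(x')\le Cm(x)$ for $x'\le x\le s_1$. For small $\delta$ the bracket therefore stays nonnegative, and
$$|H^{(i)}(x)|\le C\delta\Lambda^{2-i}m(x),\qquad i=0,1,2. \tag{A.3}$$

Set $K(z)=Ve_y+\omega(z-\gamma(s_1))^\perp$, with $\omega\geq 0$ still to be chosen. For $s\ge s_1$ put $E=\frac12(V^2-c_\mu^2)+\omega c_\mu(s-s_1)$, and solve
$$b'=-c_\mu\kappa,\qquad\kappa=c_\mu-a+g,\qquad a=(c_\mu^2+2E-b^2)^{1/2}, \tag{A.4}$$
with $b(s_1)=Ve_y\cdot\mathbf t(s_1)=(2+O(\delta))/s_1$.

Continue $\Gamma$ as the $C^1$ curve with curvature $\kappa$ and speed $|\gamma'|=c_\mu/a$. The functions $a,b$ solve the linear equations in (2.2) with the correct initial values. Hence they are indeed $K\cdot\mathbf n$ and $K\cdot\mathbf t$. With $Y=\frac12b^2-E=\frac12(c_\mu^2-a^2)$, equation (A.4) reads
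$$b'=-Y+O(Y^2)-c_\mu g. \tag{A.5}$$

**Lemma A.1.** *If $\delta$ and then $\varepsilon$ are small, $\omega$ can be chosen so that (A.4) has a global solution with $|\kappa|+|a-c_\mu|\le C\bar m(s)$. The choice is continuous in $(g,V)$, with locally uniform convergence for $g$. Moreover:*

- *If $\mu<0$, then $\omega=0$, $0<b=o(1)$, and $b-\sqrt{2E}=O(s^{-2})$ for fixed $\mu$.*
- *If $\mu>0$, then $\omega$ is comparable to $\varepsilon^{3/2}$, and $b<0$ for $s\ge\tau_*\ell$, where $\tau_*$ is an absolute constant.*

*Proof.* **The case $\mu<0$.** Take $\omega=0$, so that $E=(1+o(1))\varepsilon$. While $|Y|\le18s^{-2}$, we have $b'=-Y+G$ with $|G|\le2\delta s^{-2}$.

At $b=1/s$ this gives $b'>-s^{-2}$. At $b=\sqrt{E/2}\ge1/s$ it gives $b'>0$. Hence $b>\max(1/s,\sqrt{E/2})$, and so $|Y|=18s^{-2}$ would imply $sb\ge3$. At such a point
$$(s^2Y)'=2sY-s^2b(Y-G)$$
has the sign opposite to $Y$. Thus $|Y|\le18s^{-2}$ for all $s$, and the assertions follow.

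**The case $\mu>0$.** Put $\tau=\sqrt\varepsilon s$, $b=\sqrt\varepsilon B$, $\omega c_\mu=\varepsilon^{3/2}\Omega$ and $\mathcal Y=Y/\varepsilon$, with $0<\Omega\le1$. While $|\mathcal Y|\le C(1+\tau^{-2})$,
$$B'=-\tfrac12B^2+\Omega\tau-1+G,\qquad|G|\le2\delta(1+\tau^{-2}). \tag{A.6}$$
The function $Z=2/B$ satisfies $Z'=1-\frac12Z^2(\Omega\tau-1+G)$. It starts at $\tau_1=o(1)$ with value $\tau_1(1+O(\delta))$. For $\tau\le\frac12$ it stays between $\tau/3$ and $2\tau$, so $Z^2G=O(\delta)$ there.

By continuous dependence, as $\delta,\varepsilon\to0$ the solution $B$ converges to $2\Psi'/\Psi$, where
$$\Psi''=\tfrac12(\Omega\tau-1)\Psi,\qquad\Psi(0)=0,\quad\Psi'(0)=1.$$
The convergence is locally uniform up to the first positive zero of $\Psi$.

For $\Omega_0=(2\alpha^3)^{-1/2}$, the function $\Psi$ is a multiple of $\operatorname{Ai}((\Omega_0/2)^{1/3}\tau-\alpha)$. It is positive, $B\to-\infty$, and $\mathcal Y\to0$. Choose $\tau_*\ge20/\Omega_0$ so that this solution has $B<0$ and $|\mathcal Y|<\frac12$ for $\tau\ge\tau_*$. Consider the strip
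$$\mathcal S=\{\tau\ge\tau_*,\ B<0,\ |\mathcal Y|\le1\}.$$
For $\Omega\ge\Omega_0/2$, points of $\mathcal S$ satisfy $|B|\ge3$ and $\mathcal Y'=|B|(\mathcal Y+O(\delta))-\Omega$. Solutions thus cross both sides $\mathcal Y=\pm1$ strictly outward.

At most one value of $\Omega$ gives a solution that stays in $\mathcal S$. Indeed, the right side of (A.4) increases with $\omega$, whereas such a solution has $B\sim-\sqrt{2\Omega\tau}$. The same argument applies to the limiting equation.

Fix $\Omega_-<\Omega_0<\Omega_+$ so close together that all intermediate limiting solutions lie inside $\mathcal S$ at $\tau_*$. By uniqueness and monotonicity, the limiting solution for $\Omega_-$ exits through $\mathcal Y=1$, and that for $\Omega_+$ through $\mathcal Y=-1$. These properties persist for small $\delta$ and $\varepsilon$.

The two exit sets are open and disjoint, so exactly one $\Omega\in(\Omega_-,\Omega_+)$ stays in $\mathcal S$. Staying in $\mathcal S$ is a closed condition, so uniqueness gives continuity. Finally, $|Y|\le C\bar m$ gives the bounds. ∎

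We next construct a tube around $\Gamma$. If $\mu<0$, the part $s\ge\Lambda/4$ is a graph of slope $o(1)$.

If $\mu>0$, use polar coordinates about the zero of $K$. On $s\ge\Lambda/4$ the curve is a graph $\varphi(r)$, with
$$|\varphi'|=\frac{|b|}{ar}\le\frac\omega a\le2\omega,$$
and $\varphi$ is monotone for $s\ge\tau_*\ell$. Between two points at distance $O(\ell)$, the angle therefore changes by $O(\omega\ell)=o(1)$, so the curve does not wind between them. By monotonicity the connecting arc has length $O(\ell)$. Its total curvature is then $O(1/\Lambda+\varepsilon\ell)=o(1)$.

Put $\varpi(z)=\bar m(|z|)^{-1/2}/20$. In both cases it follows that each point of the tube
$$\{|z|\ge\Lambda/3,\ \operatorname{dist}(z,\Gamma)\le\varpi(z)\}$$
has a unique nearest point on $\Gamma$, so that $z=\gamma(s)+\rho\mathbf n(s)$. It also follows that $m(|\gamma(s)|)/m(s)\in[\frac12,2]$ for $s\ge\Lambda/4$. In the tube,
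$$|\nabla\rho|=1,\qquad\Delta\rho=\frac\kappa{1+\rho\kappa},\qquad K\cdot\nabla\rho=a(s). \tag{A.7}$$

### A.2. The linear problem along the arm

Let $\zeta$ be a smooth cutoff in $\rho/\varpi$, equal to $1$ for $|\rho|\le\varpi/2$ and to $0$ for $|\rho|\ge\varpi$. We also use three cutoffs that vary on the scale $\Lambda$:

- $\chi(z)$ equals $1$ for $|z|\le3\Lambda$ and $0$ for $|z|\ge4\Lambda$;
- $\lambda(z)\ge0$ equals a constant $\lambda_0$ for $|z|\le\Lambda$ and $0$ for $|z|\ge2\Lambda$;
- $\chi_1(s)$ equals $0$ for $s\le\Lambda/2$ and $1$ for $s\ge3\Lambda/4$.

The approximate solution is
$$u_0=\chi U^H+(1-\chi)Q,\qquad U^H(x,y)=U(x,y-H(x)),\qquad Q=\zeta q_\mu(\rho),$$
where $H=0$ for $x\le\Lambda/2$. For $s\geq\Lambda/2$ define
$$P_\Gamma w(s)=\int_{|\rho|\le\varpi(\gamma(s))/2}\psi(\rho)\cdot w(\gamma(s)+\rho\mathbf n(s))\,d\rho .$$
With $A=D\Delta+K\cdot\nabla$, set
$$g[w]=-\beta\chi_1P_\Gamma w,\qquad \mathcal Aw=Aw+f_u(u_0,0)w+\zeta q'(\rho)\,g[w](s)-\lambda w .$$
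The two middle terms of $\mathcal Aw$ are bounded by $C_2\|w\|$. We take $\lambda_0=C_2+1$.

**Lemma A.2.** *For each $\delta'>0$ there are $\beta$ and $C_*$ such that, for small $\sigma$ and then small $\varepsilon$, the equation $\mathcal Aw=-r$ has a unique solution with $\|w\|_m<\infty$ whenever $\|r\|_m<\infty$. It satisfies*
$$\|w\|_m+\|\nabla w\|_m+\|g[w]'\|_m\le C_*\|r\|_m,\qquad\|g[w]\|_m\le3\|P_\Gamma r\|_m+C\delta'\|r\|_m .$$

*Proof.* For $\nu>0$ we have
$$(\nu-A)^{-1}r=\int_0^\infty e^{-\nu t}(e^{tD\Delta}r)\circ\Phi_t\,dt.$$
This operator has norm at most $1/\nu$ on $L^\infty$, using the maximum norm on $\mathbb R^N$. It maps $L^\infty$ to $C^1_b$, uniformly in $K$.

Take $\beta$ from Lemma 3.1. We claim that for small $\varepsilon$ and all $\nu\in[0,\lambda_0]$, bounded solutions of $(\mathcal A-\nu)w=-r$ satisfy
$$\|w\|\le C\beta^{-1}\|r\|,\qquad\|g[w]\|\le\|P_\Gamma r\|+C\delta'\|r\|. \tag{A.8}$$

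Consider any sequence $\varepsilon_j\to0$ with $w_j$ and $r_j$ uniformly bounded, and any points $z_j$. Let $I_j$ be a rigid motion taking $0$ to $z_j$. If $|z_j|\ge\Lambda/2$ and $\operatorname{dist}(z_j,\Gamma_j)$ is bounded, we instead let $I_j$ take $0$ and $e_y$ to the nearest point of $\Gamma_j$ and its normal.

The functions $w_j(\Phi_{-t}I_j(z+te_y))$ solve parabolic equations whose coefficients are bounded independently of $K$. A subsequence converges locally uniformly to a bounded entire solution $\bar w$, and the sources converge weakly to some $\bar r$. The cutoffs $\lambda$ and $\chi_1$ become constant in the limit, since $|K|\le2$ where they vary. There are three cases.

1. *$|z_j|\le0.9\Lambda$.* The damping equals $\lambda_0$ in the limit, so $\|\bar w\|\le\|\bar r\|$.

2. *$|z_j|\geq0.9\Lambda$ and $\operatorname{dist}(z_j,\Gamma_j)\to\infty$.* By (3.2), the limit equation is the linearization at the rest state, with nonnegative constant damping. Hence $\|\bar w\|\le C\|\bar r\|$.

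3. *$|z_j|\geq0.9\Lambda$ and the distance is bounded.* By (A.7), and since $a\to1$ and $\kappa\to0$, the transported function $\rho$ converges to $y$ together with its spatial gradient. The limit equation is therefore that of Lemma 3.1. Testing against $\psi(y)$ times functions of $(x,t)$ shows that $\|P\bar r\|\le\liminf\|P_\Gamma r_j\|$.

If the first bound in (A.8) failed, we would normalize $\|w_j\|=1$ and choose $|w_j(z_j)|\ge\frac12$. This contradicts the three cases once $C$ is large. If the second failed at $s_j$, we would normalize $\|r_j\|=1$ and take $z_j=\gamma(s_j)$. This contradicts case 1, because $\beta\le\delta'$, or case 3. So (A.8) holds, with constants independent of $\sigma$.

For $\nu=\lambda_0$, the operator $\mathcal A-\nu$ is invertible by a Neumann series. The method of continuity then shows that $\mathcal A$ is invertible, and the resolvent formula bounds $\nabla w$.

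To insert the weight, let $\log\tilde m$ be a mollification of $\log m(|z|)$ at unit scale. Then $\tilde m/m=1+O(\sigma)$. The first two derivatives of $\log\tilde m$, and $K\cdot\nabla\log\tilde m$, are $O(\sigma)$. Since $\psi$ and $q'$ decay exponentially, conjugation by $\tilde m$ changes $\mathcal A$ and $P_\Gamma$ by $O(\sigma)$ as operators from $C_b^1$, respectively $L^\infty$, to $L^\infty$. For small $\sigma$ the weighted estimates follow from (A.8). Differentiating $P_\Gamma w$ bounds $g[w]'$. ∎

### A.3. Gluing

We look for a solution $u=u_0+\chi v+w$, with $v$ defined on the disk $\mathbb D=\{|z|\le5\Lambda\}$. For a constant $C_\sharp$ to be chosen, let $\mathcal K$ be the set of $(g,V,v,w)$ satisfying (A.1) and
$$|g'|\le C_\sharp m,\qquad\|v\|_{C^1(\mathbb D)}\le\varepsilon^{4/5},\qquad\|w\|_m\le C_\sharp ,$$
with $w$ continuous. Define
$$\begin{aligned}r_{\rm out}={}&\mathcal F(u_0+\chi v)-\chi\mathcal F(U+v)-\zeta q'(\rho)g(s)\\&+\big[f(u,\mu)-f(u_0+\chi v,\mu)-f_u(u_0,0)w\big].\end{aligned}$$
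The second derivatives of $v$ cancel in this expression. Since $\chi\lambda=\lambda$,
$$\mathcal F(u)=(\mathcal Aw+r_{\rm out})+\chi\big(\mathcal F(U+v)+\lambda w\big)+\zeta q'(\rho)\,(g-g[w]). \tag{A.9}$$

**Lemma A.3.** *On $\mathcal K$ we have $\|r_{\rm out}\|_m\le C_1$ and $\|P_\Gamma r_{\rm out}\|_m=o(1)$. The constant $C_1$ is independent of $\delta,\beta,\sigma$ and $C_\sharp$.*

*Proof.* The square bracket is $O((|w|+\varepsilon^{4/5})|w|)=o(m)$.

Let $\mathcal F_0$ denote $\mathcal F$ with $K=e_y$ and $\mu=0$. By Hypothesis 2.2 and Schauder estimates, $U-q(y-h_*)$ is $o(1/x)$ in $C^2$. Put $k=2h_*'H'+H'^2$, so that $g=-H''-k/2$. Using (A.3),
$$\begin{aligned}\mathcal F_0(U^H)&=-H''DU_y-2H'DU_{xy}+H'^2DU_{yy}\\&=gq'-H''(D-1)q'+k\,(Dq''+\tfrac12q')+o(m).\end{aligned}\tag{A.10}$$
Here the coefficients are evaluated at $x$ and the profiles at $y-h(x)$.

In the tube, $y-h(x)=\rho(1+O(\Lambda^{-2}))$ and $x-s=O(|\rho|/\Lambda)$. The derivatives of $g$, $H''$ and $k$ are $O((1+C_\sharp)m)$. At a cost $o(m)$, we may therefore evaluate (A.10) at $s$ and $\rho$ and insert the factor $\zeta$.

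For $|z|\le3\Lambda$, we have
$$\mathcal F(U^H+v)-\mathcal F(U+v)=\mathcal F_0(U^H)+O\big(\varepsilon^{4/5}(|H|+|H'|)\big)=\mathcal F_0(U^H)+o(m).$$

For $|z|\ge3\Lambda$, the functions $\nabla\zeta$, $\Delta\zeta$ and $K\cdot\nabla\zeta$ are bounded. The errors caused by $\zeta$ are therefore $O(e^{-\gamma_0\varpi})=o(m)$. Also $a-c_\mu+\kappa=g$ for $s>s_1$. For $s\le s_1$ this identity holds up to $O(\Lambda^{-4}+\varepsilon)=o(m)$, by (A.2). Hence (A.7) gives
$$\begin{aligned}\mathcal F(Q)&=\zeta\Big(a-c_\mu+\frac{\kappa D}{1+\rho\kappa}\Big)q_\mu'+o(m)\\&=\zeta\big(gq'+\kappa(D-1)q'\big)+o(m).\end{aligned}$$

On the annulus $3\Lambda\le|z|\le4\Lambda$, the weight $m$ is comparable to $\Lambda^{-2}$, and $U^H-Q=o(1/\Lambda)$ in $C^1$. The commutators with $\chi$, the quadratic interpolation error, and all terms containing $v$, $\mu$ or $K-e_y$ are thus $o(m)$. So on the annulus
$$\mathcal F(u_0+\chi v)-\chi\mathcal F(U+v)=\chi\mathcal F_0(U^H)+(1-\chi)\mathcal F(Q)+o(m).$$

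Altogether,
$$r_{\rm out}=\zeta\big[k_1(s)(D-1)q'+k_2(s)(Dq''+\tfrac12q')\big]+o(m),\qquad|k_i|\le Cm.$$
Both assertions follow from (3.1). ∎

We now fix the constants. Take $\delta$ as in Lemma A.1, and then $\delta'$ with $CC_1\delta'\le\delta/2$. Take $\beta$, $C_*$ and $\sigma$ from Lemma A.2, and put $C_\sharp=C_1C_*$.

Given a point of $\mathcal K$, let $w^+=-\mathcal A^{-1}r_{\rm out}$ and $g^+=g[w^+]$. By Lemmas A.2 and A.3, these satisfy the conditions defining $\mathcal K$.

For the tip, define on $\mathbb D$
$$\begin{aligned}r_{\rm in}={}&(K-Ve_y)\cdot\nabla U+(K-e_y)\cdot\nabla v+\lambda w\\&+f(U+v,\mu)-f(U,0)-f_u(U,0)v,\end{aligned}$$
and extend it by zero. On $\mathbb D$ we have $r_{\rm in}=\mu f_\mu(U,0)+O(\varepsilon^{7/5})$. Put $V^+=1-\langle W,r_{\rm in}\rangle$. By the definition of $M=1$,
$$V^+-c_\mu=-\mu+O(\varepsilon^{7/5}).$$
Use Hypothesis 2.3 with $\eta=\sigma/200$, and a fixed bounded right inverse, to solve
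$$\mathcal Lv^++(V^+-1)U_y=-r_{\rm in}.$$
Sobolev embedding and interior estimates give
$$\|v^+\|_{C^{1,1/2}(\mathbb D)}\le C_\eta e^{5\eta\Lambda}\varepsilon=C_\eta\varepsilon^{19/20}\le\varepsilon^{4/5}.$$

Thus $(g,V,v,w)\mapsto(g^+,V^+,v^+,w^+)$ maps $\mathcal K$ into itself. Use locally uniform convergence for $g$ and $w$, and $C^1$ convergence for $v$. Then $\mathcal K$ is closed and convex, and the image is relatively compact.

The map is also continuous. If the data converge, then by Lemma A.1 so do $\omega$, the curves and their curvatures. The sources converge boundedly almost everywhere, and any limit of the $w^+$ solves the limiting linear equation, whose solution is unique. The tip equation depends continuously on its source.

The Schauder–Tychonoff theorem gives a fixed point. There $\mathcal F(U+v)+\lambda w=0$ on $\mathbb D$, so all three terms of (A.9) vanish. Hence $u$ is a bounded solution of (2.1), and it is smooth by elliptic regularity.

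We have $u-u_0\to0$ uniformly as $\mu\to0$, so these solutions unwind to $U$. For $\mu>0$ they are outgoing, by Lemma A.1. For $\mu<0$, we have $u-Q=O(|z|^{-2})$, and $\mathbf t$ converges at the integrable rate $s^{-2}$. So $\Gamma$ is asymptotic to a line, on which $b=\sqrt{2E}$. This proves Theorem 5.1.

### A.4. The far field

It remains to prove Theorem 4.1(ii). Let $\mu>0$ and $T=2\pi/\omega$. Along a ray from the center, the solution of (1.1) is a $T$-periodic function $\mathbf u(r,t)$ satisfying
$$\mathbf u_t=D\big(\mathbf u_{rr}+r^{-1}\mathbf u_r+(\omega r)^{-2}\mathbf u_{tt}\big)+f(\mathbf u,\mu).$$
All its derivatives are bounded. For $r_j\to\infty$, a subsequence of $\mathbf u(r_j+x,t)$ therefore converges to a $T$-periodic solution $\bar u$ of the one-dimensional equation.

The arm crosses the ray with speed $a|K|/|b|$, which is $1+O(\varepsilon)$ for large $r$. So $\bar u$ consists of pulses located at $\xi(t+nT)$, $n\in\mathbb Z$, for a single function $\xi$. The profile $p(y,t)=\bar u(\xi(t)+y,t)$ equals $q(y)+o(1)$ for $|y|\le3T/4$. By Lemma 3.3, it is exponentially small between the pulses.

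Let $\tilde\psi$ be $\psi$ cut off smoothly to $|y|\le T/3$. By the implicit function theorem we may adjust $\xi$ so that $\langle\tilde\psi,p-q\rangle=0$. Then $\xi'=1+o(1)$, and
$$p_t=Dp_{yy}+\xi'p_y+f(p,\mu),\qquad p(y,t)=p\big(y-\xi(t+T)+\xi(t),\,t+T\big). \tag{A.11}$$

We claim that for small $\varepsilon$, any two such solutions have the same $p$ and $\xi'$. Put $v=p_1-p_2$, $e=\xi_1'-\xi_2'$, and $N=\sup_{t,\,|y|\le2T/3}|v|$. Testing the equation for $v$ against $\tilde\psi$, and using $L_0^*\psi=0$, gives $\|e\|=o(N)$.

For $0.55T\le|y|\le2T/3$, the second identity in (A.11) gives
$$|v(y,t)|\le\sup_{t,\,|y|\le T/2}|v|+CTe^{-\gamma_0T/4}\|e\| .$$
Hence $|v|\ge N/2$ somewhere in $|y|\le0.55T$.

Suppose that $N>0$ along a sequence $\varepsilon\to0$. Translates of $v/N$ then converge to a nonzero bounded entire solution of one of two equations. The first is the linearization at the rest state. The second is $v_t=L_0v$ with $\langle\psi,v\rangle=0$. Hypothesis 2.1 excludes both, which proves the claim.

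Apply the claim to a solution and its time translates. It shows that $p$ and $\xi'=c_\infty$ are independent of $t$. Thus every far-field limit is a translate of one wave train $q_\infty(x-c_\infty t)$, of wavelength $c_\infty T$.

For large $r$, define $\Theta(r)$ by $L^2$ projection of $\mathbf u(r,\cdot)$ onto the translates of this wave train. The convergence includes $r$-derivatives, so $\Theta'\to1$. ∎

## Appendix B. Proof of Theorem 4.2

We drop the index $j$, and $o(1)$ now refers to $j\to\infty$. By (2.2), $(|K|^2)'=2\omega a$, and $a\ge\frac12$ for all large $s$. If $\omega<0$, then $|K|^2$ would become negative. This proves (i).

Now let $\omega>0$ and let the sequence be outgoing. After a rotation through an angle $o(1)$, we have $K=(-\omega y,\,V+\omega x)$ with $V\to1$. Put
$$\bar\varepsilon=|V-c_\mu|+\omega^{2/3},\qquad\mathcal E(x)=V-c_\mu+\omega x .$$

**Step 1: the arm is a graph.** Choose $x_0\to\infty$ so slowly that $x_0\sqrt{\bar\varepsilon}\to0$ and $x_0\|u-U\|_{C^2(|z|\le9x_0)}\to0$. Then $a=1+o(1)$ uniformly for $s\ge x_0/2$.

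Choose $X\ge\omega^{-1/2}$ with $\omega X\to0$, so slowly that $b^2=|K|^2-a^2>0$ for $s\ge X/3$. This is possible by (2.2). Since the wave is outgoing,
$$b<0\quad\text{for } s\ge X/3. \tag{B.1}$$
For $x_0/2\le s\le9X$, the relations $K=e_y+o(1)$ and $a=1+o(1)$ force $\mathbf n=e_y+o(1)$. This part of $\Gamma$ is therefore a graph of slope $o(1)$. By (2.2), the later part avoids $|z|\le4X$.

Let $\tilde\chi(y)$ equal $1$ for $|y|\le\log^2\omega$ and $0$ for $|y|\ge2\log^2\omega$. By Definition 2.4, Lemma 3.3 and the implicit function theorem, we can write for $x_0\le x\le2X$
$$\tilde\chi(y)\,u(x,y+h(x))=q_\mu(y)+w(x,y),\qquad Pw=0.$$
Here $h$ is smooth and lies within $o(1)$ of the graph of $\Gamma$. The slope $p=h'$ and its derivatives are $o(1)$. The function $w$ and its derivatives are $o(1)$ in $L^2_y\cap L^\infty_y$.

**Step 2: a Riccati equation.** Put $F=p^2+|V-c_\mu|+\omega x$. Substitution in (2.1) gives
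$$Lw-p'Dq'=-p^2Dq''-\mathcal Eq'+\mathcal R. \tag{B.2}$$
The remainder $\mathcal R$ has two kinds of terms.

- Some are linear in $p'$, $w$, $\nabla w$ and $\nabla^2w$, with coefficients that are $o(1)$ together with their first derivatives.
- The others are $o(F)$ in $H^1_y$, with $x$-derivative $o(F+|p'|)$ in $L^2_y$. They include $\omega(y+h)pq_\mu'$, because $h=o(x)$. They also include the cutoff errors, which are $O(\omega^2)$ by Lemma 3.3.

Fix $x_*\in[2x_0,X]$ and a small constant $\eta_0>0$. Multiply $(w,p')$ by $\operatorname{sech}\eta_0(x-x_*)$ and by a unit-scale cutoff at the ends of $[x_0,2X]$. This preserves $Pw=0$, so Lemma 3.2 applies.

The commutators with the weight and the terms of the first kind are absorbed on the left. So is the variation of $p^2$, since
$$p(x)^2-p(x_*)^2=o(1)\int_{x_*}^xp'$$
and integration from $x_*$ is bounded in this weighted space. The cutoff contributes $O(e^{-\eta_0(x_*-x_0)}+e^{-\eta_0X})$. By Sobolev embedding in $x$, we obtain on $[2x_0,X]$
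$$|p'|+\|w\|_{H^2_y}+\|w_x\|_{H^1_y}+\|w_{xx}\|_{L^2_y}\le C(F+x^{-2}).$$

Now apply $P$ to (B.2) and use (3.1). The corrected slope
$$\tilde p=p-\partial_x\langle\psi,Dw\rangle=p+O(F+x^{-2})$$
satisfies
$$\tilde p'=-\tfrac12\tilde p^2+\mathcal E+o\big(\tilde p^2+|V-c_\mu|+\omega x+x^{-2}\big). \tag{B.3}$$
By Hypothesis 2.2 and the choice of $x_0$, we have $x\tilde p=2+o(1)$ at $x=2x_0$.

**Step 3: selection by the arm.** Put $\tau=\sqrt{\bar\varepsilon}\,x$ and $B=\tilde p/\sqrt{\bar\varepsilon}$. Along a subsequence, $\mathcal E/\bar\varepsilon\to e+\Omega\tau$, where $|e|+\Omega^{2/3}=1$. The argument following (A.6) shows that $B\to2\Psi'/\Psi$ up to the first positive zero of $\Psi$, where
$$\Psi''=\tfrac12(e+\Omega\tau)\Psi,\qquad\Psi(0)=0,\quad\Psi'(0)=1.$$

Suppose that $\Psi$ has a positive zero. Near that zero, $B$ is large and negative, and (B.3) gives $B'\le-B^2/4$. Then $\tilde p$ reaches $-1$ at some $x=O(\bar\varepsilon^{-1/2})$. This contradicts $\tilde p=o(1)$, so $\Psi$ is positive.

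Suppose next that $\Psi$ is not a decaying Airy function. Then $2\Psi'/\Psi\sim\sqrt{2(e+\Omega\tau)}$ as $\tau\to\infty$. At some large fixed $\tau$ we therefore have
$$\sqrt{\mathcal E}<\tilde p<2\sqrt{\mathcal E}.$$
Beyond this point, $\omega\le\mathcal E^{3/2}/10$, and the error in (B.3) is $o(\mathcal E)$ while the two inequalities hold. They consequently persist up to $x=X$. It follows that
$$h(X)-h(X/2)\ge C^{-1}X\sqrt{\mathcal E(X)}\to\infty,\qquad|h(X/2)|\le CX\sqrt{\mathcal E(X)} .$$
In the second bound, the initial range contributes only $O(|\log\bar\varepsilon|)$, while $X\sqrt{\bar\varepsilon}\ge\bar\varepsilon^{-1/4}$.

On the other hand, by (B.1) the polar angle about the center $(-V/\omega,0)$ decreases along this part of $\Gamma$. Hence
$$h(X)-h(X/2)\le C\omega X\,|h(X/2)|+o(1).$$
This is a contradiction, since $\omega X\to0$.

Therefore $\Omega>0$, and $\Psi$ is a multiple of $\operatorname{Ai}((\Omega/2)^{1/3}(\tau+e/\Omega))$. It vanishes at $0$ and is positive afterwards, so $e=-\alpha(2\Omega^2)^{1/3}$. This holds along every convergent subsequence, and we conclude that
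$$c_\mu-V=(1+o(1))\,\alpha\,(2\omega^2)^{1/3}. \tag{B.4}$$

**Step 4: selection by the tip.** Fix a small $\eta>0$, and write $\|\cdot\|_\eta$ for the norm of $L^2_\eta$. Translate $u$ by $o(1)$ so that $v=u-U$ is orthogonal to $U_x$ and $U_y$ in $L^2_\eta$. With $\tilde\varepsilon=|\mu|+|V-1|+\omega$, we have
$$\mathcal Lv+(V-1)U_y+\mu f_\mu(U,0)=O\big(\omega(1+|z|)+\tilde\varepsilon(|v|+|\nabla v|)+|v|^2+\mu^2\big). \tag{B.5}$$
Although $v$ is not uniformly small, we claim that
$$\big\||v|^2\big\|_\eta=o(\|v\|_\eta)+O(\omega). \tag{B.6}$$

The region $|z|\ge X$ contributes $O(\omega)$. Fix $\vartheta>0$ and $n>0$. The region where $|v|\le\vartheta$ contributes at most $\vartheta\|v\|_\eta$.

The remaining set $\Sigma=\{|z|\le X,\ |v|>\vartheta\}$ moves off to infinity as $j\to\infty$. It lies within bounded distance of $\Gamma\cup\Gamma_*$, and hence in a thin sector about the positive $x$-axis. On the $n$-neighbourhood of $\Sigma$ we have $v_x=o(1)$, because both arms are asymptotically horizontal pulses there. For $z\in\Sigma$ it follows that
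$$|v(z-ne_x)|\ge\vartheta/2,\qquad|z-ne_x|\le|z|-n/2 .$$
Consequently
$$\int_\Sigma e^{-2\eta|z|}\,dz\le4\vartheta^{-2}e^{-\eta n}\|v\|_\eta^2 .$$
Since $v$ is bounded, taking $n$ large and then $\vartheta$ small proves (B.6).

Hypothesis 2.3, (B.5) and (B.6) give $\|v\|_{H^2_\eta}\le C\tilde\varepsilon$. Pairing (B.5) with $W$ then yields
$$V-1+\mu\langle W,f_\mu(U,0)\rangle=o(\tilde\varepsilon)+O(\omega).$$
Since $M=1$, this says that $c_\mu-V=\mu+o(|\mu|+|c_\mu-V|)+O(\omega)$. Together with (B.4), we obtain
$$\mu=(1+o(1))\,\alpha\,(2\omega^2)^{1/3}.$$
In particular $\mu>0$. Restoring $c$, $d$ and $M$ gives (4.1). ∎
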